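\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qp}{\overline{\Q}_p}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Fs}{F^{\mathrm{sol}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
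\newcommand{\bw}{\mathbf{w}}
\newcommand{\mm}{\mathbf{m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{SOLVABLE POINTS ON TORSORS UNDER MODULAR ABELIAN VARIETIES}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a modular abelian variety, of any dimension, over a totally real field $F$. We prove that every torsor under $A$ has a point over a solvable extension of $F$, provided that no simple factor of $A$ has potentially good reduction everywhere. Nothing is assumed about the period or the local points of the torsor, or about the residual Galois representations of $A$. The theorem applies to all semistable abelian varieties of $\GL_2$-type over $\Q$, and to $J_0(N)$ for squarefree $N$. When $[F:\Q]$ and the period are odd, the hypothesis on the reduction is unnecessary. On the way, we show that the anticyclotomic characters at which CM points do not vanish are Zariski dense, and that at each such character Kolyvagin's classes span all of the patched Selmer groups.
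\end{abstract}

\tableofcontents

\section{Introduction}

When a variety over a number field $F$ has no rational point, one would like to know what kind of extension is needed to produce one. It is an old open question whether radicals always suffice, that is, whether every geometrically integral $F$-variety has a point over the maximal solvable extension $\Fs$. P\'al \cite{Pal} proved this for smooth projective curves of genus $0$, $2$, $3$ and $4$.

For a torsor $X$ under an abelian variety $A$, the question is whether the class of $X$ in $\HH^1(F,A)$ is split by $\Fs$. Let $n$ be the period of $X$, which is the order of this class. If $F(A[n])/F$ is solvable, then the answer is trivially yes. In general one has to construct points of infinite order on $A$ over solvable extensions, and to control their position in the Mordell--Weil group. \c{C}iperiani and Wiles \cite{CW} did this for everywhere locally soluble curves of genus one over $\Q$ with semistable Jacobian. For many such curves, Kim \cite{Kim} has recently obtained solvable points with better control on the ramification, by means of Kolyvagin's conjecture.

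This paper concerns the problem in higher dimension. Kolyvagin's method is available for abelian varieties of $\GL_2$-type \cite{Nek,MMZ}, and the known cases of his conjecture \cite{Zhang,Sweeting} produce nonzero Selmer classes that are split by ring class fields. Those cases come with conditions on the prime, such as $p>2$ and good reduction at $p$, while an arbitrary torsor can involve any prime and need not be locally trivial. We know of no earlier result that treats all torsors under a geometrically simple abelian variety of dimension greater than one with nonsolvable torsion fields. To state ours, we need a definition.

\begin{definition}
Let $F$ be a totally real field. A simple abelian variety $A/F$ is \emph{modular} if $L=\End(A)\otimes\Q$ is a totally real field of degree $\dim A$, and the representations $V_\lambda A$, for the primes $\lambda$ of $L$, are attached to a Hilbert cusp form over $F$ of parallel weight $2$ and trivial central character. An arbitrary abelian variety over $F$ is \emph{modular} if its simple factors are.
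\end{definition}

\begin{theorem}\label{main}
Let $A$ be a modular abelian variety over a totally real field $F$. Let $X$ be a torsor under $A$, defined over $F$ or over a CM quadratic extension of $F$. Assume one of the following:
\begin{itemize}
\item[(i)] no simple factor of $A$ has potentially good reduction everywhere;
\item[(ii)] $[F:\Q]$ and the period of $X$ are odd.
\end{itemize}
Then $X(\Fs)\neq\emptyset$.
\end{theorem}

Condition (i) holds for $J_0(N)$ with $N$ squarefree, and for the Jacobian of every Shimura curve $X_0^D(N)$ with $D>1$. Condition (ii) covers the torsors of odd period under every quotient of every $J_0(N)$.

\begin{corollary}
Let $A/\Q$ be a simple abelian variety of $\GL_2$-type that does not have potentially good reduction everywhere, for instance a semistable one. Then every torsor under $A$ has a solvable point.
\end{corollary}

\begin{proof}
By \cite{Ribet,KW}, $A$ is attached to a newform of weight $2$. The character of this form is even, so it cuts out a totally real abelian field $F$. Over $F$ the traces of Frobenius are totally real, and $A_F$ is modular by the proof of Lemma \ref{basechange} below. Apply Theorem \ref{main}(i). A semistable $A/\Q$ has a bad prime by \cite{Fontaine}, and the reduction there is not potentially good.
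\end{proof}

\begin{corollary}
Let $C/F$ be a smooth projective geometrically connected curve whose Jacobian $J$ is modular and satisfies {\rm(i)}. Then $C$ has a divisor of degree one over $\Fs$, and the map $\Br(C)\to\Br(C_{\Fs})$ is zero.
\end{corollary}

\begin{proof}
We have $\Br(\Fs)=0$. Hence an $\Fs$-point of $\Pic^1_C$ comes from a divisor, and $\Br(C_{\Fs})$ embeds in $\HH^1(\Fs,\Pic C_{\overline F})$. The group $\HH^1(F,\Pic C_{\overline F})$ is a quotient of $\HH^1(F,J)$. Both assertions now follow from Theorem \ref{main}.
\end{proof}

\begin{remark}
The theorem leaves open the modular varieties that satisfy neither (i) nor (ii), and it says nothing about non-modular ones. Some such condition is needed for any argument with CM points: if $[F:\Q]$ is even and $A$ has good reduction everywhere, then all twists by ring class characters have root number $+1$. If $F(A[2])/F$ is solvable, the parity of the period in (ii) is irrelevant, so the theorem contains that of \cite{CW}.
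\end{remark}

We deduce Theorem \ref{main} from a statement about finite Galois modules. Let $A$ be simple and modular, with $\End(A)$ equal to the maximal order $\OO_L$. Let $\fp\mid p$ be a prime of $L$, let $T$ be the $\fp$-adic Tate module, and put $T_n=T/p^nT$. For a CM quadratic extension $K/F$ and a nonzero ideal $\fc$ of $\OO_F$, put $\OO_\fc=\OO_F+\fc\OO_K$. Let $K[\fc]$ be the ring class field with Galois group $\widehat K^\times/K^\times\widehat F^\times\widehat\OO_\fc^\times$ over $K$. If $P\mid p$ is a prime of $F$, then $\Gal(K[P^\infty]/K)$ is the product of a finite group and $\Z_p^{[F_P:\Q_p]}$. Write $K_\infty$ for the fixed field of its torsion subgroup.

\begin{definition}\label{pair}
The pair $(K,P)$ is a \emph{Heegner pair} for $A$ if:
\begin{itemize}
\item[(a)] $P$ splits in $K$;
\item[(b)] the places of bad reduction split in $K$, except that when $[F:\Q]$ is even there is exactly one place $v_0$ among them that does not, and $v_0$ is inert and of toric reduction;
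\item[(c)] $\End(A_{K_\infty})=\OO_L$.
\end{itemize}
\end{definition}

\begin{theorem}\label{ringclass}
Suppose that $F(A[\fp])/F$ is not solvable. There is an integer $e\geq0$, which does not change when $F$ is replaced by a finite totally real extension inside $\Fs$, with the following property. Let $(K,P)$ be a Heegner pair for $A$. Let $x\in\HH^1(K,T_n)$ be unramified everywhere, and trivial at the places above $p$ and at the places of bad reduction. Then the image of $p^{2e}x$ in $\HH^1(K,A)$ is split by a ring class field of $K$.
\end{theorem}

The proof of Theorem \ref{main} has a local step and a global step. In the first, a solvable extension with prescribed completions makes the class locally trivial. In the second, the remaining class is treated by global duality. This division of labor is used for tori in \cite{Ros}. For abelian varieties, duality alone only makes the class divisible, and one still needs points.

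They are obtained as follows. Call a character of $\Gal(K_\infty/K)$ good if it has order greater than $2$ and occurs in the space of CM points. We show that the good characters are Zariski dense. As a result, the trivial module of any length is a quotient of a lattice built from good characters. By duality, $p^{2e}x$ lifts to the twist of $T$ by this lattice, if ramification is allowed at a bounded number of auxiliary primes. Letting these primes vary along an ultrafilter puts the lift in a vector space of characteristic zero, and we show that Kolyvagin's classes span this space.

Density, as opposed to the existence of one good character, is what handles the primes that arise in higher dimension. If $\fp\mid2$, the image of Galois on $A[\fp]$ can be $\mathrm{SL}_2(\mathbf F_{2^a})$ with $a\geq2$. This group has nonzero $\HH^1$ on its standard module, and complex conjugation may act trivially. The auxiliary primes then fail to detect some classes, which is the source of the factor $p^{2e}$. To absorb that factor one must work modulo high powers of $p$, and a single nontrivial character is not congruent to $1$ modulo such powers.

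In \S\ref{CM} we prove the density statement. In \S\ref{exhaustion} we prove that Kolyvagin's classes span. In \S\ref{splitting} we construct the lifts and prove both theorems.

\section{Nonvanishing phenomena for CM points}\label{CM}

Until Theorem \ref{ringclass} is proved, $A$, $\fp$, $K$ and $P$ are as in its statement. Fix embeddings $\overline F\subset\C$ and $L_\fp\subset\Qp$. Let $\OO$ be the ring of integers of $L_\fp$, and put $G_\infty=\Gal(K[P^\infty]/K)$ and $\Gamma=\Gal(K_\infty/K)$.

Let $B$ be the quaternion algebra over $F$ ramified at the real places other than the fixed one, and also at $v_0$ if $[F:\Q]$ is even. Fix an embedding $K\subset B$ and a point $z_0\in\C\smallsetminus\mathbf R$ with stabilizer $K^\times$. For a compact open $U\subset\widehat B^\times$, let $\Sh_U$ be the Shimura curve over $F$ with complex points
\[
B^\times\backslash(\C\smallsetminus\mathbf R)\times\widehat B^\times/U\widehat F^\times,
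\]
with the cusps added if there are any. It is connected over $F$. The CM points $s(g)=[z_0,g]$ are defined over ring class fields of $K$. They satisfy $\sigma_t s(g)=s(tg)$ for $t\in\widehat K^\times$, where $t\mapsto\sigma_t$ is the suitably normalized reciprocity map.

Let $\pi$ be the direct limit over $U$ of the spaces of elements of $\mathrm{Mor}_F(\Sh_U,A)\otimes\Q$ that kill the Hodge class on each geometric component. Since $A$ is modular, $\pi$ is an irreducible representation of $\widehat B^\times$ over $L$, and $\pi\otimes_L\C=\bigotimes_v\pi_v$ is the finite part of the Jacquet--Langlands transfer of the Hilbert form \cite[\S3.2]{YYZ}. For $f\in\pi$ put $y(f)=f(s(1))\in A(K^{\mathrm{ab}})_\Q$. Then
\[
y(gf)=f(s(g)),\qquad y(tf)=\sigma_t\,y(f)\qquad(g\in\widehat B^\times,\ t\in\widehat K^\times).
\]
Let $\cC=y(\pi)$, and write $\cC(E)=\cC\cap A(E)_\Q$ for $K\subset E\subset K^{\mathrm{ab}}$.

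The next proposition is a variant of the nonvanishing theorems of Cornut and Vatsal. The separation of Galois elements used in its proof is theirs \cite{CV}, and the use of the Andr\'e--Oort property for this purpose is due to Cornut \cite{Cornut}.

\begin{proposition}\label{faithful}
The group ring $\Z[G_\infty]$ acts faithfully on $\cC(K[P^\infty])$.
\end{proposition}

\begin{proof}
Let $0\neq\theta\in\Z[G_\infty]$. Let $J\subset\widehat K^\times$ be the group of ideles with trivial component at $P$, and let $J^0=J\cap\widehat\OO_K^\times$. Write
\[
\theta=\sum_{j=1}^r\sigma_{t_j}\theta_j,\qquad t_j\in\widehat K^\times,\quad\theta_j\in\Z[J],
\]
where the $\sigma_{t_j}$ lie in distinct cosets of the image of $J$ in $G_\infty$, and $\theta_1$ has nonzero image in $\Z[G_\infty]$.

We first find $f\in\pi^{J^0}$ with $\theta_1f\neq0$. Choose a complex character $\psi$ of $G_\infty$ of finite order with $\psi(\theta_1)\neq0$. For each finite $v\neq P$, there is a nonzero linear form $\ell_v$ on $\pi_v$ that transforms under $K_v^\times$ by $\psi_v$. If $v\neq v_0$, then either $v$ splits in $K$ or $\pi_v$ is an unramified principal series, and in both cases such a form exists for every character of $K_v^\times/F_v^\times$ (see \cite{Tunnell} and \cite[Ch.\,1]{YYZ}). If $v=v_0$, then $\pi_v$ is an unramified character, and both $\pi_v$ and $\psi_v$ are trivial on $K_v^\times=F_v^\times\OO_{K,v}^\times$. Since $\psi_v$ is unramified, $\ell_v$ is nonzero on some $\OO_{K,v}^\times$-invariant vector. Take a pure tensor having these vectors at a large finite set of places and spherical vectors at the remaining $v\neq P$. Applying the $\ell_v$ shows that $\theta_1$ does not kill it. So $\theta_1$ does not kill $\pi^{J^0}$.

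Put $f_j=\theta_jf$. Identify $B_P$ with $M_2(F_P)$ so that $K_P$ is diagonal, and let $h_n=\left(\begin{smallmatrix}1&\varpi^{-n}\\0&1\end{smallmatrix}\right)\in B_P^\times$ for a uniformizer $\varpi$. As $h_n$ commutes with $J$, we have $y(h_nf)\in\cC(K[P^\infty])$ and
\[
\theta\,y(h_nf)=\sum_j f_j(s(t_jh_n)).
\]
Suppose that this vanishes for all $n$. After scaling, the $f_j$ are morphisms on a single curve $\Sh_U$. The points $s(t_jh_n)$ are all defined over $K[\fc P^\infty]$ for one ideal $\fc$. Almost all primes inert in $K/F$ split completely in $K[\fc P^\infty]/K$, and reduction at two of them shows that $A(K[\fc P^\infty])$ has finite torsion. Therefore the morphism $\Phi=\sum f_j\circ\mathrm{pr}_j\colon\Sh_U^r\to A$ takes finitely many values on the points $s_n=(s(t_jh_n))_j$.

The conductor of each coordinate of $s_n$ tends to infinity. So the Zariski closure of $\{s_n\}$ has a component $Z$ of positive dimension, and no coordinate is constant on $Z$. The $s_n$ all have the same Mumford--Tate group. For such sets of special points, the components of the closure are special subvarieties, unconditionally \cite[Th.\,1.2.1]{KY}. Thus $Z$ is defined by a $\Q$-subgroup of $(\mathrm{R}_{F/\Q}PB^\times)^r$ that surjects onto each factor. The factors are $\Q$-simple, and an automorphism of one of them that preserves the split real place is inner. By Goursat's lemma, either $Z$ is a geometric component of $\Sh_U^r$, or two coordinates $i\neq j$ are related on $Z$ by a Hecke correspondence.

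Suppose that the second alternative holds, and put $t=t_j^{-1}t_i$. For infinitely many $n$ there is then $k_n\in K^\times$ such that $h_n^{-1}k_nth_n$ lies in a fixed compact subset of $\widehat B^\times/\widehat F^\times$. At $P$ we have
\begin{equation}\label{conj}
h_n^{-1}\begin{pmatrix}a&0\\0&b\end{pmatrix}h_n=\begin{pmatrix}a&(a-b)\varpi^{-n}\\0&b\end{pmatrix}.
\end{equation}
It follows that $k_nt$ stays in a compact subset of $\widehat K^\times/\widehat F^\times$. The subgroup $K^\times/F^\times$ is discrete there, because $K$ is CM. So we may assume that $k_n=k$ is constant. The upper right entry in \eqref{conj} now forces $(kt)_P\in F_P^\times$. Hence $\sigma_t$ lies in the image of $J$, contrary to the choice of the $t_j$.

So $Z$ is a geometric component of $\Sh_U^r$, and $\Phi$ is constant on it. Then $f_1$ is constant on one geometric component of $\Sh_U$, and hence on each of them. Since $f_1$ kills the Hodge classes, $f_1=0$ in $\pi$. This is a contradiction.
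\end{proof}

A character $\chi\colon\Gamma\to\Qp^\times$ of finite order is \emph{good} if $\chi^2\neq1$ and $\chi$ occurs in $\cC(K_\infty)\otimes_L\Qp$. The set of good characters is stable under $\Gal(\Qp/L_\fp)$.

\begin{proposition}\label{dense}
No nonzero element of $\Lambda=\OO[[\Gamma]]$ vanishes at all good characters. Consequently, for each $n$ there are a finite quotient $G$ of $\Gamma$ and an $\OO[G]$-module $N$, free of finite rank over $\OO$, such that
\begin{itemize}
\item[(i)] $N$ surjects onto the trivial module $\OO/p^n$;
\item[(ii)] every character of $G$ occurring in $N^*=\Hom_\OO(N,\OO)$ is good.
\end{itemize}
\end{proposition}

\begin{proof}
We use the following consequence of a theorem of Monsky \cite[\S2]{Monsky}. For each nonzero element of $\Z_p[[\Gamma]]$, there are $\gamma_1,\dots,\gamma_s\in\Gamma\smallsetminus\{1\}$ such that every character of finite order at which the element vanishes is trivial on some $\gamma_i$. Taking norms gives the same statement for $\Lambda$.

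Suppose that a nonzero element of $\Lambda$ vanishes at all good characters. Take the $\gamma_i$ attached to it, and let $\gamma_0\neq1$ be a square in $\Gamma$. Then $\prod_{i=0}^s(\gamma_i-1)$ is a nonzero element of $\Z[\Gamma]$ that kills $\cC(K_\infty)$. Lift it to $\Z[G_\infty]$ and multiply by the sum of the torsion elements of $G_\infty$. The product is nonzero and kills $\cC(K[P^\infty])$, which contradicts Proposition \ref{faithful}.

Now list the good characters as $\chi_1,\chi_2,\dots$, and let $I_r\subset\Lambda$ be the common kernel of $\chi_1^{-1},\dots,\chi_r^{-1}$. These closed ideals decrease, and their intersection is zero by what we have just shown. Since $\Lambda$ is compact, some $I_r$ lies in the kernel of the augmentation $\Lambda\to\OO/p^n$. Take $N=\Lambda/I_r$.
\end{proof}

\section{Exhaustion by Kolyvagin classes}\label{exhaustion}

Put $V=T\otimes\Q_p$ and $W=V/T=A[\fp^\infty]$, and identify $T_n$ with $W[p^n]$. Let $c$ be complex conjugation. Let $\Pi=\Gal(\overline F/\Fs)$, and let $\Omega$ be the kernel of the action of $\Pi$ on $T$. The image of $\Pi$ on $A[\fp]$ is not solvable, so it is irreducible. In particular, no nonzero subquotient of a power of $W$ has nonzero $\Pi$-invariants.

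The determinant gives a perfect alternating pairing $T\times T\to\OO(1)$, which is a multiple of the pairing defined by a polarization. By Tate local duality, the images of the local Kummer maps in the cohomology of $T_n$ are their own orthogonal complements for this pairing.

We begin by defining the constant $e$. Note that $(cg)^2\in\Omega$ for $g\in\Omega$, and that a class in $\HH^1(\Pi,W)$ restricts to a homomorphism on $\Omega$.

\begin{lemma}\label{exponent}
There is an integer $e$ such that $p^e$ kills every $z\in\HH^1(\Pi,W)$ with $z((cg)^2)=0$ for all $g\in\Omega$.
\end{lemma}

\begin{proof}
First, $\HH^1(\Pi/\Omega,W)$ is finite; we recall the argument (cf.\ \cite{Serre1}). The Lie algebra $\mathfrak h$ of the compact $p$-adic Lie group $\Pi/\Omega$ acts semisimply on $V$. By irreducibility, either $\mathfrak h=0$ or $V^{\mathfrak h}=0$. In both cases $\HH^1(\mathfrak h,V)=0$, so $\HH^1(\Pi/\Omega,V)=0$. Thus the cofinitely generated group $\HH^1(\Pi/\Omega,W)$ has corank zero.

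It remains to bound $z|_\Omega$. The hypothesis says that $z(cgc)=-z(g)$ for $g\in\Omega$. Since $z|_\Omega$ is $\Pi$-equivariant, the same holds with $c$ replaced by $\tau c\tau^{-1}$ for any $\tau\in\Pi$. So for $\delta=\tau c\tau^{-1}c\in\Pi$ we get $\delta z(g)=z(\delta g\delta^{-1})=z(g)$. The elements $\delta$ generate a normal subgroup $\Delta$ of $\Pi$. It acts nontrivially on $V$, since otherwise $\Pi$ would preserve the two eigenlines of $c$. Hence $V^\Delta=0$, and $z(\Omega)$ lies in the finite group $W^\Delta$.
\end{proof}

The lemma involves only $\Pi$, $c$ and $W$, so $e$ has the invariance asserted in Theorem \ref{ringclass}.

Fix a finite subextension $H/K$ of $K_\infty$, with group $G$. Then $H/F$ is Galois, and $c$ acts on $G$ by inversion. Let $S$ consist of the infinite places, the places above $p$, and the places of bad reduction. A \emph{Kolyvagin prime of level $k$} is a prime $q\notin S$ of $F$ that is unramified in $H(T_{k+1})$ and has Frobenius conjugate to $c$ there. Such a prime is inert in $K$ and then splits completely in $H$. Both $\mathbf Nq+1$ and the trace of Frobenius $a_q$ lie in $p^{k+1}\OO$.

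For a place $w\mid q$ of $H$ and $n\leq k$, we have $\HH^1(H_w,T_n)=\Hom(K_q^\times,T_n)$. This is the direct sum of the unramified part and the \emph{transverse} part, which consists of the homomorphisms that kill $F_q^\times$. Each part is isomorphic to $T_n$. Each is isotropic for the local pairing, by the formula for the tame symbol, because $-1$ is a $p^k$th power in $K_q$.

We let $k$ tend to infinity by the patching method of Sweeting \cite{Sweeting}. Fix a nonprincipal ultrafilter on the positive integers; ``for almost all $k$'' refers to it. An \emph{ultraprime} $\bq$ is a sequence $(q_k)$ in which $q_k$ is a Kolyvagin prime of level $k$, taken up to equality for almost all $k$. Let $\mm$ and $\Sigma$ be finite sets of ultraprimes, with $k$th terms $m_k$ and $\Sigma_k$. Consider the group of classes in $\HH^1(H,T_n)$ that are
\begin{itemize}
\item arbitrary above $\Sigma_k$,
\item transverse above $m_k\smallsetminus\Sigma_k$,
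\item in the image of the local Kummer map at all other places.
\end{itemize}
Its order is bounded as $k$ varies, so the ultraproduct $\Sel_n(\mm)^\Sigma$ of these groups is finite. Since $W^\Pi=0$, it is the $p^n$-torsion subgroup of $\Sel_{n'}(\mm)^\Sigma$ for every $n'\geq n$. Hence
\[
\Sel_\OO(\mm)^\Sigma=\varprojlim_n\Sel_n(\mm)^\Sigma
\]
is free of finite rank over $\OO$, and its image in $\Sel_n(\mm)^\Sigma$ has bounded index. Put $\Sel(\mm)^\Sigma=\Sel_\OO(\mm)^\Sigma\otimes\Q_p$, and omit $\Sigma$ when it is empty. All of these spaces lie in $\cU=\bigcup_\Sigma\Sel(\emptyset)^\Sigma$, and all are stable under $\Gal(H/F)$.

Call $z=(z_{n,k})\in\Sel_\OO(\emptyset)^\Sigma$ \emph{split} if, for each $n$ and almost all $k$, the image of $z_{n,k}$ in $\HH^1(H,A)$ dies over some ring class field of $K$. The split elements form an $\OO[G]$-module; let $\cV\subset\cU$ be its span. The classes $p^az_{n+a,k}$ and $z_{n,k}$ agree in $\HH^1(H,W)$ for almost all $k$. Therefore
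\begin{equation}\label{saturated}
\text{every element of }\cV\cap\Sel_\OO(\emptyset)^\Sigma\text{ is split.}
\end{equation}

The same limit process, applied to $\bigoplus_{w\mid q_k}\HH^1(H_w,T_n)$, gives a space $\cL_\bq=\cL_\bq^{\mathrm{ur}}\oplus\cL_\bq^{\mathrm{tr}}$ and a map $\loc_\bq\colon\cU\to\cL_\bq$. Both summands are free of rank $2$ over $L_\fp[G]$. Let $\langle a,b\rangle_\bq\in L_\fp$ be the limit of the sums $\sum_{w\mid q_k}\mathrm{inv}_w(a\cup cb)$. This pairing is perfect, both summands are isotropic, and the elements of $G$ are self-adjoint. Global reciprocity gives
\begin{equation}\label{reciprocity}
\sum_\bq\langle z,z'\rangle_\bq=0\qquad(z,z'\in\cU).
\end{equation}
A subscript $\chi$ will denote the $\chi$-eigenspace after extension of scalars from $L_\fp$ to $\Qp$. The pairing is perfect on each of the four-dimensional spaces $\cL_{\bq,\chi}$.

\begin{lemma}\label{lagrangian}
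For all $\mm$, $\bw$ and $\chi$, the image of $\Sel(\mm)^{\bw}_\chi$ in $\cL_{\bw,\chi}$ has dimension $2$.
\end{lemma}

\begin{proof}
The local conditions away from $\bw$ are self-dual. By Poitou--Tate duality \cite[I.4.10]{Milne}, the order of the image of $\Sel_n(\mm)^\bw$ at $\bw$ is the square root of the order of the local group. As $\Sel_\OO(\mm)^\bw$ has image of bounded index in $\Sel_n(\mm)^\bw$, the image of $\Sel(\mm)^\bw$ has half the dimension of $\cL_\bw$. It is isotropic by \eqref{reciprocity}. So each of its eigenspaces has dimension at most $2$, and therefore exactly $2$.
\end{proof}

\begin{lemma}\label{chebotarev}
Assume that $\chi^2\neq1$. Let $x_0\in\cU$ satisfy $cx_0=\pm x_0$, and let $x$ be its $\chi$-component $($possibly zero$)$. Let $(a_i,b_i)$ be finitely many pairs in $\cU_\chi$, each linearly independent modulo $x$. Then there is an ultraprime $\bu$, outside any given finite set, such that $\loc_\bu x=0$ and each pair $(\loc_\bu a_i,\loc_\bu b_i)$ is a basis of $\cL^{\mathrm{ur}}_{\bu,\chi}$.
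\end{lemma}

\begin{proof}
Choose $\Sigma$ so that all the given classes come from $Z=\Sel(\emptyset)^\Sigma$, and put $Z_0=\Sel_\OO(\emptyset)^\Sigma$. A sequence $g=(g_k)$ in $\Omega$ defines $\ev_g\in\Hom_\OO(Z_0,T)$, by the rule that $\ev_g(z)\equiv z_{n,k}(g_k)$ modulo $p^n$ for almost all $k$. The maps $\ev_g$ form a subgroup $E$, which is closed by a diagonal argument. It is stable under the action of $\Gal(\overline F/H)$ on $T$.

If all $\ev_g$ kill $z$, then for each $n$ we have $z_{n,k}|_\Omega=0$ for almost all $k$. Lemma \ref{exponent} then gives $p^ez=0$, so $z=0$. By Definition \ref{pair}(c) and Faltings' theorem, $V$ is a simple $\Q_p[\Gal(\overline F/H)]$-module with commutant $L_\fp$. So every stable $\Q_p$-subspace of $\Hom_{L_\fp}(Z,V)$ is the annihilator of an $L_\fp$-subspace of $Z$. It follows that $E$ is open in $\Hom_{L_\fp}(Z,V)$.

Consider the $L_\fp$-linear maps $h\colon Z\to V$ that commute with $c$ and vanish on the $c$-stable subspace $L_\fp[G]x_0$. The element $c$ exchanges the distinct eigenspaces $Z_\chi$ and $Z_{\chi^{-1}}$. Hence, after extension of scalars, these maps restrict to all linear maps $Z_\chi/\Qp x\to V\otimes_{L_\fp}\Qp$. Since $L_\fp$ is infinite, we can choose $h$ so that every pair $(h(a_i),h(b_i))$ is a basis. After scaling, $h=\ev_g$ for some $g$.

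For each $k$, take a finite Galois extension of $F$ that contains $H(T_{k+1})$ and kills the classes $z_{n,k}$, for $n\leq k$ and $z$ in a basis of $Z_0$. Choose a prime $u_k$ with Frobenius $cg_k$ in this extension. It is a Kolyvagin prime of level $k$, and it can be chosen outside any finite set. At the corresponding place of $H$, each $z\in Z$ is unramified, and its value on the Frobenius element $(cg_k)^2$ is, in the limit,
\[
c\,\ev_g(cz)+\ev_g(z)=2h(z).
\]
Projection to this one place identifies $\cL^{\mathrm{ur}}_{\bu,\chi}$ with $V\otimes_{L_\fp}\Qp$. So $\bu=(u_k)$ has the required properties.
\end{proof}

The next lemma is Kolyvagin's construction \cite{Kol}; see \cite{Gross}, and \cite[\S\S4--5]{Nek} for Shimura curves. We go through it because we allow every $p$ and every type of reduction. We write $\mm\bq$ for $\mm\cup\{\bq\}$.

\begin{lemma}\label{classes}
Let $\chi$ be a good character of $G$. There are split classes $\kappa_\mm\in\Sel_\OO(\mm)$, one for each $\mm$, and $L_\fp[G]$-isomorphisms $\varphi_\bq\colon\cL_\bq^{\mathrm{ur}}\to\cL_\bq^{\mathrm{tr}}$, such that $\kappa_\emptyset$ has nonzero $\chi$-component and
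\begin{equation}\label{fs}
\loc_\bq\kappa_{\mm\bq}=\varphi_\bq(\loc_\bq\kappa_\mm)\qquad(\bq\notin\mm).
\end{equation}
\end{lemma}

\begin{proof}
Choose $f\in\pi$ such that $y(f)\in\cC(H)$ has nonzero $\chi$-component, and scale it to a morphism $\Sh_U\to A$. Choose $\fc$ so that $K[\fc]$ contains $H$ and the field of definition of $s(1)$. The group $(K^\times\cap\widehat F^\times\widehat\OO_K^\times)/F^\times$ is finite. So we may also assume that $\fc$ has two coprime divisors $\fc'$, each with $K^\times\cap\widehat F^\times\widehat\OO_{\fc'}^\times=F^\times$.

Let $m$ be a squarefree product of inert primes outside a suitable finite set; ultraprimes avoid this set for almost all $k$. By the choice of $\fc$, the extension $K[\fc m]/K[\fc]$ is unramified away from $m$. Its group is $\prod_{q\mid m}G_q$, where $G_q$ is the inertia group at $q$ and is cyclic of order $\mathbf Nq+1$. Identify $U_q$ with $\GL_2(\OO_{F,q})$, put $g_q=\mathrm{diag}(\varpi_q,1)$, and let $y_m=f(s(\prod_{q\mid m}g_q))\in A(K[\fc m])$. The Euler system relations \cite[\S4]{Nek} are
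\[
\mathrm{Tr}_{G_q}\,y_{mq}=a_qy_m\ \text{ up to torsion},\qquad
y_{mq}\equiv\Fr_q\,y_m\ \text{ modulo each prime above }q.
\]
We tensor all groups of points with $\OO$ over $\OO_L$. This removes the torsion over ring class fields, as $W^\Pi=0$.

Fix a generator $\sigma_q$ of $G_q$, and put $D_q=\sum_{i=1}^{\mathbf Nq}i\sigma_q^i$ and $D_m=\prod_{q\mid m}D_q$. Then $(\sigma_q-1)D_q=\mathbf Nq+1-\mathrm{Tr}_{G_q}$. If the primes dividing $m$ have level $k$, the Kummer class of $D_my_m$ in $\HH^1(K[\fc m],T_k)$ is therefore invariant under $\prod G_q$. It descends uniquely to a class $d_m\in\HH^1(K[\fc],T_k)$, whose image in the cohomology of $A$ dies over $K[\fc m]$. We check three local properties.

Away from $m$, the image of $d_m$ in the local cohomology of $A$ is unramified. So it is killed by the product $\nu$ of the orders of the component groups of $A$ over $K[\fc]$ \cite[I.3.8]{Milne}.

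Above $q\mid m$, the operator $D_q$ acts on reductions as $\mathbf Nq(\mathbf Nq+1)/2$, which is divisible by $p^k$. So $d_m$ dies over the completion of $K[\fc m]$, which means that it is transverse.

Above a prime $q\nmid m$ of level $k$, let $Q$ be a $p^k$th root of the reduction of $D_my_m$, and identify $T_k$ with its reduction. The value of $d_m$ on Frobenius is $(\Fr_q^2-1)Q$. The value of $d_{mq}$ on $\sigma_q$ is the reduction of $-(\sigma_q-1)D_{mq}y_{mq}/p^k$. By the two relations, this is
\[
\bigl(a_q-(\mathbf Nq+1)\Fr_q\bigr)Q=\Fr_q(\Fr_q^2-1)Q,
\]
where we used $\Fr_q^2-a_q\Fr_q+\mathbf Nq=0$ and $a_q(\Fr_q^2-1)Q=0$. So the two values differ by $\Fr_q$. This is the same automorphism at every place above $q$, and it does not depend on $m$.

Let $\kappa_\mm$ be defined by the sequence of classes $\nu\cdot\mathrm{cores}_{K[\fc]/H}(d_{m_k})\in\HH^1(H,T_k)$. The three properties pass to the corestrictions, since the primes involved split completely in $K[\fc]/K$. Finally, $\kappa_\emptyset$ is a nonzero multiple of the Kummer class of $y(f)$.
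\end{proof}

We now come to the main result of this section. Its first step is the usual rigidity argument for Kolyvagin systems \cite{Kol,MR,Howard}.

\begin{proposition}\label{span}
If $\chi$ is a good character of $G$, then $\cV_\chi=\cU_\chi$.
\end{proposition}

\begin{proof}
We pass to $\chi$-components throughout, and drop $\chi$ from the notation. Thus $\kappa_\mm\in\cV$, $\kappa_\emptyset\neq0$, and the spaces $\cL^{\mathrm{ur}}_\bq$ and $\cL^{\mathrm{tr}}_\bq$ are planes in duality.

We start with an observation. Let $z\in\Sel(\mm)^\bw$ and $\bu\notin\mm\cup\{\bw\}$, and suppose that $\kappa_\mm$ and $z$ localize to a basis of $\cL_\bu^{\mathrm{ur}}$. Then
\begin{equation}\label{obs}
\langle z,\kappa_{\mm\bu}\rangle_\bw\neq0.
\end{equation}
Indeed, $\loc_\bu\kappa_{\mm\bu}$ is nonzero by \eqref{fs}, and it is orthogonal to $\loc_\bu\kappa_\mm$ by \eqref{reciprocity}. So it is not orthogonal to $\loc_\bu z$. Now apply \eqref{reciprocity} to $z$ and $\kappa_{\mm\bu}$; only $\bu$ and $\bw$ contribute.

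\emph{Step 1. If $\kappa_\mm\neq0$, then $\kappa_\mm$ spans $\Sel(\mm)$.} Otherwise take $z\in\Sel(\mm)$ independent of $\kappa_\mm$, take any $\bw$, and choose $\bu$ by Lemma \ref{chebotarev} with $x_0=0$. At $\bw$, the classes $z$ and $\kappa_{\mm\bu}$ satisfy the same isotropic condition. This contradicts \eqref{obs}.

Suppose now that the proposition fails. Then some eigenvector of $c$ has a $\chi$-component $x\notin\cV$. Choose $\Sigma$ with $x\in\Sel(\emptyset)^\Sigma$. It is nonempty by Step 1.

\emph{Step 2. There is $\bu\notin\Sigma$ with $\loc_\bu x=0$ and $\loc_\bw\kappa_\bu\neq0$ for all $\bw\in\Sigma$.} Let $\bw\in\Sigma$. We claim that $\Sel(\emptyset)^\bw$ contains an element $z_\bw$ outside the plane spanned by $x$ and $\kappa_\emptyset$. If not, Lemma \ref{lagrangian} shows that $\Sel(\emptyset)^\bw$ is this plane, and that $\loc_\bw$ is injective on it. By \eqref{fs}, $\kappa_\bw$ is then ramified at $\bw$. So $\kappa_\emptyset$ and $\kappa_\bw$ span the plane, and $x\in\cV$. This proves the claim. Now choose $\bu$ by Lemma \ref{chebotarev}, applied to $x$ and the pairs $(\kappa_\emptyset,z_\bw)$, and use \eqref{obs}.

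\emph{Step 3.} For $\bw\in\Sigma$, the class $\kappa_{\bu\bw}$ is ramified at $\bw$ by \eqref{fs}, so it is independent of $\kappa_\bu$. By Lemma \ref{chebotarev}, there is $\bv\notin\Sigma\cup\{\bu\}$ at which every pair $(\kappa_\bu,\kappa_{\bu\bw})$ localizes to a basis. Put $\Sigma'=\Sigma\cup\{\bv\}$. Since $\loc_\bu x=0$, the class $x$ lies in the source of the map
\[
\partial\colon\Sel(\bu)^{\Sigma'}\longrightarrow\bigoplus_{\bw\in\Sigma'}\cL_\bw^{\mathrm{tr}}
\]
that takes transverse components. By Step 1, $\ker\partial$ is spanned by $\kappa_\bu$. For each $\bw\in\Sigma'$, the linear form $\lambda_\bw=\langle\kappa_\bu,\cdot\rangle_\bw$ on $\cL^{\mathrm{tr}}_\bw$ is nonzero. By \eqref{reciprocity}, the image of $\partial$ lies in the hyperplane $\sum\lambda_\bw=0$.

For $\bw\in\Sigma'$, the vector $\partial\kappa_{\bu\bw}$ is nonzero and supported at $\bw$. It therefore spans the line $\ker\lambda_\bw$. For $\bw\in\Sigma$, the vector $\partial\kappa_{\bu\bv\bw}$ is supported at $\bv$ and $\bw$. Its component at $\bv$ is $\varphi_\bv(\loc_\bv\kappa_{\bu\bw})$, which is not proportional to $\varphi_\bv(\loc_\bv\kappa_\bu)=\partial\kappa_{\bu\bv}$. So $\lambda_\bv=-\lambda_\bw\neq0$ on this vector. Together, these $2|\Sigma|+1$ vectors span the hyperplane. Hence $\Sel(\bu)^{\Sigma'}$ is spanned by classes $\kappa_\mm$, and $x\in\cV$. This is a contradiction.
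\end{proof}

\section{Splitting torsors}\label{splitting}

We first lift a class with finite coefficients into the spaces of the previous section. We keep the notation introduced there. For a set $S'$ of places, $G_{K,S'}$ is the Galois group of the maximal extension of $K$ unramified outside $S'$.

\begin{proposition}\label{lift}
Let $x\in\HH^1(G_{K,S},T_n)$ be trivial at all places above $S$. Let $N$ be an $\OO[G]$-module, free of finite rank over $\OO$, with a surjection $\varepsilon$ onto the trivial module $\OO/p^n$. Then there are a finite set $\Sigma$ of ultraprimes and an $\OO[G]$-linear map $N^*\to\Sel_\OO(\emptyset)^\Sigma$ whose image contains an element $z$ with $z_{n,k}=\mathrm{res}_{H/K}(p^{2e}x)$ for almost all $k$.
\end{proposition}

\begin{proof}
For $k\geq n$, define $M_k$ by the exact sequence of $G_{K,S}$-modules
\[
0\longrightarrow M_k\longrightarrow T_k\otimes_\OO N\overset{\varepsilon}{\longrightarrow}T_n\longrightarrow0.
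\]
Its Cartier dual $M_k^D$ is a submodule of $M^D=\Hom(T\otimes_\OO\ker\varepsilon,\mu_{p^\infty})$, and $M^D$ is a power of $W$ as a $\Pi$-module. The maps $\HH^1(K,M_k^D)\to\HH^1(K,M^D)\to\HH^1(\Pi,M^D)$ are therefore injective. The group $\HH^1(G_{K,S},M^D)$ is artinian. By Lemma \ref{exponent}, there are thus $g_1,\dots,g_r\in\Omega$ such that $p^e$ kills each of its elements that vanishes on all of the $(cg_i)^2$.

For each $k$, take a finite Galois extension of $F$ that contains $H(T_{k+1})$ and kills the finite group $\HH^1(G_{K,S},M_k^D)$. Choose distinct primes $q_{1,k},\dots,q_{r,k}\notin S$ with Frobenius elements $cg_1,\dots,cg_r$ in it. They define a set $\Sigma$ of $r$ ultraprimes. Put $S_k=S\cup\Sigma_k$. By construction, $p^e$ kills
\[
Y_k=\ker\Bigl(\HH^1(G_{K,S_k},M_k^D)\to\bigoplus_{q\in\Sigma_k}\HH^1(K_q,M_k^D)\Bigr).
\]
By Poitou--Tate duality \cite[I.4.10]{Milne}, each of the groups
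\[
\ker\Bigl(\HH^2(G_{K,S_k},M_k)\to\bigoplus_{v\mid S_k}\HH^2(K_v,M_k)\Bigr),\qquad
\mathrm{coker}\Bigl(\HH^1(G_{K,S_k},M_k)\to\bigoplus_{v\mid S}\HH^1(K_v,M_k)\Bigr)
\]
is dual to a subquotient of $Y_k$. So $p^e$ kills both.

The class $x$ lifts locally to $T_k\otimes N$ at every place above $S_k$. Above $S$ this holds because $x$ is trivial. Above $\Sigma_k$ it holds because $x$ is unramified and the local action on the modules is trivial. So the coboundary of $x$ lies in the first group, and $p^ex$ lifts to $\HH^1(G_{K,S_k},T_k\otimes N)$. Above $S$, the localizations of this lift come from $M_k$. Using the second group, we can multiply the lift by $p^e$ and correct it to obtain a lift $x_k$ of $p^{2e}x$ that is trivial above $S$.

The restriction of $x_k$ to $H$ lies in
\[
(\HH^1(H,T_k)\otimes_\OO N)^G=\Hom_{\OO[G]}(N^*,\HH^1(H,T_k)).
\]
Its values are trivial above $S$ and unramified outside $S_k$, so they satisfy the Kummer condition away from $\Sigma_k$. Letting $k$ vary gives the desired map $N^*\to\Sel_\OO(\emptyset)^\Sigma$. For $z$, take the image of any $\OO$-linear form $N\to\OO$ that lifts $\varepsilon$.
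\end{proof}

\begin{proof}[Proof of Theorem \ref{ringclass}]
Take $G$ and $N$ from Proposition \ref{dense}, let $H\subset K_\infty$ be the field with group $G$, and take $z$ from Proposition \ref{lift}. Only good characters occur in $\OO[G]z$, so $z\in\cV$ by Proposition \ref{span}. By \eqref{saturated}, $z$ is split. Hence the image of $p^{2e}x$ in $\HH^1(K,A)$ dies over a ring class field.
\end{proof}

To deduce Theorem \ref{main}, we need to know that its hypotheses survive the base changes that we shall make.

\begin{lemma}\label{basechange}
Let $A/F$ be simple and modular, and let $F'\subset\Fs$ be a finite totally real extension of $F$. Then $A_{F'}$ is isogenous to a power of a simple modular abelian variety. If $A_{F'}$ is simple, then $\End(A_{F'})\otimes\Q=L$.
\end{lemma}

\begin{proof}
The algebra $E=\End(A_{F'})\otimes\Q$ acts faithfully on $\HH_1(A(\C),\Q)^c$, which is a line over $L$. So the commutant of $E$ on this space is a subfield $L'$ of $L$, and $E\simeq M_r(L')$ with $r=[L:L']$. Thus $A_{F'}$ is isogenous to $(A')^r$, where $A'$ is simple, of dimension $[L':\Q]$, with endomorphism algebra $L'$. By Faltings' theorem, the two-dimensional representations attached to $A'$ are absolutely irreducible, and their Frobenius traces generate $L'$. The same applies over the Galois closure of $F'/F$. Solvable base change to that field, followed by solvable descent to $F'$, shows that these representations are automorphic \cite[Lem.\,1.4]{BLGHT}.
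\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $X$ is defined over a CM quadratic extension $K_0/F$, and that its class $\xi$ is $p$-primary for a prime $p$, which is odd in case (ii). Let $R=\mathrm R_{K_0/F}(A_{K_0})$. By Shapiro's lemma, we may regard $\xi$ as a class in $\HH^1(F,R)$, and it suffices to split it there. The variety $R$ is isogenous to the product of $A$ and a quadratic twist of $A$. So $R$ is modular, and it satisfies (i) if $A$ does.

Call a finite extension of $F$ inside $\Fs$ \emph{admissible} if it is totally real and, in case (ii), of odd degree. By Lemma \ref{basechange}, we may replace $F$ by any admissible extension, and $K_0$ by the compositum. Choose one over which $R$ has as many simple factors as possible. There is then an isogeny $\prod A_i\to R$, where each $A_i$ is simple and modular, and $\End(A_i)$ is a maximal order that stays the same in all further admissible extensions. Let $e$ be at least as large as the constant of Theorem \ref{ringclass} for each $A_i$ and each $\fp\mid p$ to which that theorem applies. These constants are unaffected by the base changes below.

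Let $F_{\mathrm{cyc}}$ be the cyclotomic $\Z_p$-extension of $F$; its layers are admissible. The field $K_0F_{\mathrm{cyc}}$ has $p$-cohomological dimension at most $1$ \cite[II.3.3]{Serre2}. So for every $a$,
\[
\HH^2(F_{\mathrm{cyc}},R[p^a])=\HH^2(K_0F_{\mathrm{cyc}},A[p^a])=0,
\]
and $\xi$ becomes divisible by $p^a$ over some layer. Take $a$ large and pass to that layer. Then $\xi$ is the image of $p^{2e}\eta$ for a $p$-primary class $\eta\in\HH^1(F,\prod A_i)$. We decompose $\eta$ according to the factors $A_i$ and the primes $\fp\mid p$, and treat each component separately. Changing notation, we may assume that $A$ is one of the $A_i$ and that $\eta$ is the image of a class $x\in\HH^1(F,T_n)$. We must show that $\Fs$ splits $p^{2e}\eta$.

If $F(A[\fp])/F$ is solvable, then so is $F(T_n)/F$. In that case $x$ dies over an abelian extension of $F(T_n)$, and we are done. Assume from now on that $F(A[\fp])/F$ is not solvable.

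Let $S_0$ consist of the places above $p$, the places of bad reduction, and the finite places at which $x$ is ramified. Any given finite Galois extensions of finitely many completions of $F$ are realized by a solvable Galois extension of $F$ \cite[Lem.\,4.1.2]{CHT}. So there is a totally real solvable Galois extension $F'/F$ such that, at every place above $S_0$, the class $x$ is trivial and $A$ is semistable. We adjust $F'$ as follows.

In case (ii), replace $F'$ by the fixed field of a Sylow $2$-subgroup of $\Gal(F'/F)$. This field is admissible. Since $p$ is odd, $x$ is still trivial at all of its places above $S_0$. Let $P$ be any of its primes above $p$.

In case (i), adjoin to $F'$ the square root of a positive integer that is a square in $\Q_p$ but not in $F'$. Then $F'$ has even degree and at least two primes above $p$. By (i), $A$ has bad reduction at some place $v_0$ of $F'$. The reduction there is semistable, and it is purely toric because $L$ acts on the rational character group of the toric part. Let $P\neq v_0$ be a prime above $p$.

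In both cases we now replace $F$ by $F'$. It remains to choose $K$. Let $F_1/F$ be the finite Galois extension over which all geometric endomorphisms of $A$ are defined. Choose finitely many good primes $v\nmid p$, unramified in $F_1$, whose Frobenius elements generate $\Gal(F_1/F)$. By weak approximation, there is a CM quadratic extension $K/F$ that satisfies (a) and (b) of Definition \ref{pair} and is ramified at these primes $v$.

The decomposition group of such a prime in $G_\infty$ is a quotient of $K_v^\times/F_v^\times\OO_{K,v}^\times$, which has order $2$. So its image in $\Gamma$ is trivial, and $v$ has residue degree one in $K_\infty/F$. It follows that $F_1\cap K_\infty=F$, which gives (c). Thus $(K,P)$ is a Heegner pair, and the restriction of $x$ to $K$ satisfies the hypotheses of Theorem \ref{ringclass}. That theorem shows that $p^{2e}\eta$ dies over a ring class field of $K$, and this field lies in $\Fs$.
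\end{proof}

\begin{thebibliography}{BLGHT}

\bibitem[BLGHT]{BLGHT} T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. 47 (2011).

\bibitem[CW]{CW} M. \c{C}iperiani, A. Wiles, \emph{Solvable points on genus one curves}, Duke Math. J. 142 (2008), 381--464.

\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[Co]{Cornut} C. Cornut, \emph{Non-trivialit\'e des points de Heegner}, C. R. Math. Acad. Sci. Paris 334 (2002).

\bibitem[CV]{CV} C. Cornut, V. Vatsal, \emph{CM points and quaternion algebras}, Doc. Math. 10 (2005); \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in $L$-functions and Galois Representations, Cambridge Univ. Press, 2007.

\bibitem[Fo]{Fontaine} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. 81 (1985).

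\bibitem[Gr]{Gross} B. Gross, \emph{Kolyvagin's work on modular elliptic curves}, in $L$-functions and Arithmetic, Cambridge Univ. Press, 1991.

\bibitem[Ho]{Howard} B. Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. 140 (2004).

\bibitem[KW]{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture I, II}, Invent. Math. 178 (2009).

\bibitem[Ki]{Kim} C.-H. Kim, \emph{On the arithmetic of Tate--Shafarevich groups via Kolyvagin's conjecture}, arXiv:2609.15328.

\bibitem[KY]{KY} B. Klingler, A. Yafaev, \emph{The Andr\'e--Oort conjecture}, Ann. of Math. 180 (2014).

\bibitem[Ko]{Kol} V. Kolyvagin, \emph{On the structure of Selmer groups}, Math. Ann. 291 (1991).

\bibitem[MMZ]{MMZ} L. Mastella, A. Matar, F. Zerman, \emph{Vanishing of $\mathrm{Sha}(A/K)[\mathfrak P^\infty]$ and its consequences for the anticyclotomic Iwasawa theory of $\GL_2$-abelian varieties}, arXiv:2608.29337.

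\bibitem[MR]{MR} B. Mazur, K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. 168 (2004).

\bibitem[Mi]{Milne} J. Milne, \emph{Arithmetic Duality Theorems}, 2nd ed., 2006.

\bibitem[Mo]{Monsky} P. Monsky, \emph{On $p$-adic power series}, Math. Ann. 255 (1981).

\bibitem[Ne]{Nek} J. Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, in $L$-functions and Galois Representations, Cambridge Univ. Press, 2007.

\bibitem[Pa]{Pal} A. P\'al, \emph{Solvable points on projective algebraic curves}, Canad. J. Math. 56 (2004), 612--637.

\bibitem[Ri]{Ribet} K. Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, in Modular Curves and Abelian Varieties, Birkh\"auser, 2004, 241--261.

\bibitem[Ro]{Ros} Z. Rosengarten, \emph{Splitting $p$-primary cohomology classes of tori in characteristic $p$}, arXiv preprint, 2025.

\bibitem[Se1]{Serre1} J.-P. Serre, \emph{Sur les groupes de congruence des vari\'et\'es ab\'eliennes}, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964).

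\bibitem[Se2]{Serre2} J.-P. Serre, \emph{Galois Cohomology}, Springer, 1997.

\bibitem[Sw]{Sweeting} N. Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.

\bibitem[Tu]{Tunnell} J. Tunnell, \emph{Local $\epsilon$-factors and characters of $\GL(2)$}, Amer. J. Math. 105 (1983).

\bibitem[YZZ]{YYZ} X. Yuan, S.-W. Zhang, W. Zhang, \emph{The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Studies 184, 2013.

\bibitem[Zh]{Zhang} W. Zhang, \emph{Selmer groups and the indivisibility of Heegner points}, Camb. J. Math. 2 (2014).

\end{thebibliography}

\end{document}
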